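\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Sph{\mathbb S}
\def\Vol{\operatorname{Vol}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\vt{\vartheta}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title[The volume conjecture for highly twisted links]{The Regge symmetry, circle packings,\\ and the volume conjecture for highly twisted links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kashaev's volume conjecture says that a quantum invariant of a hyperbolic link grows exponentially, at a rate given by the volume of the complement. We prove it for every prime twist-reduced diagram with at least two twist regions, provided that all twist regions are long enough. No condition is imposed on the arrangement of the twist regions or on their signs. The main tool is an identity, derived from the Regge symmetry, between two state sums with supplementary angles.
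\end{abstract}

\maketitle

\section{Introduction}
This article proves the volume conjecture for highly twisted knots and links. Denote by $J_N(L)$ the Kashaev invariant of a link $L$, that is, its $N$-th colored Jones polynomial, normalized to be $1$ on the unknot and evaluated at $e^{2\pi i/N}$, see \cite{Ka,MM}.

\begin{thm}\label{thm:main}
For every $n\ge2$ there is a number $\tau(n)$ with the following property. Let $L$ be a knot or link with a connected, prime, twist-reduced diagram which has $n$ twist regions, each with at least $\tau(n)$ crossings. Then $L$ is hyperbolic, and there is a constant $C>0$ such that
\[
|J_N(L)|=(C+o(1))\,N^{3/2}\exp\Big(\frac N{2\pi}\Vol(\Sph^3\setminus L)\Big)\qquad\text{as }N\to\infty .
\]
In particular, $\frac{2\pi}N\log|J_N(L)|$ converges to $\Vol(\Sph^3\setminus L)$.
\end{thm}

The terminology is that of \cite{La,FP}. A \emph{twist region} is a maximal row of crossings in which two strands wind around each other in the same sense. A diagram is \emph{prime} if it is not visibly a connected sum. It is \emph{twist-reduced} if every simple closed curve that meets it only by passing through two crossings bounds a row of bigons between them. Every hyperbolic link has a prime twist-reduced diagram with at least two twist regions, and the theorem applies as soon as enough crossings are added to each of them. The links obtained in this way need not be alternating, and their volumes are unbounded. We do not compute $\tau(n)$, and we prove nothing about diagrams with short twist regions.

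Relations between quantum invariants and volumes go back to the asymptotic formula of Ponzano and Regge for $6j$-symbols \cite{PR}, proved by Roberts \cite{Ro}. That formula turns Regge's symmetries of the symbols \cite{Re} into symmetries of tetrahedra, for which Akopyan and Izmestiev \cite{AI} found a geometric proof in all three geometries. Kashaev's conjecture \cite{Ka} is the counterpart of the Ponzano--Regge formula for link complements.

Among hyperbolic knots, the conjecture has been established for knots with few crossings \cite{O1,OY,O2}, for twist knots with sufficiently many twists \cite{CZ}, and for double twist knots \cite{Mu}. The volumes of these knots are bounded. Van der Veen \cite{vdV} proved a version of the conjecture for links built from regular ideal octahedra, and a version for polyhedra was proved in \cite{CGV} for those built from tetrahedra. The results closest in form to Theorem \ref{thm:main} concern a different conjecture, that of Chen and Yang, for Dehn fillings of fundamental shadow links \cite{Sh,MWYY}. There the invariant before filling is a product of $6j$-symbols. In our situation the manifold before filling is glued from two right-angled polyhedra that come from an arbitrary triangulation of the sphere, and no such product formula is available.

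We express $J_N(L)$ through a function $Z$ of $n$ colors and its derivatives at integer points. The values of $Z$ at these points are sums of positive terms, and near the middle color they are governed by a circle packing. The difficulty lies in the derivatives away from the middle color, whose terms have both signs and can be too large. It is resolved by an idea suggested by the hyperbolic Regge symmetry. Mohanty \cite{Mo} and Doyle and Leibon \cite{DL} explain that symmetry by attaching to a tetrahedron two ideal octahedra with supplementary dihedral angles. We show that our state sums hardly change when all angles are replaced by their supplements (Theorem \ref{thm:suppl}). The \emph{product} of two supplementary sums can be estimated term by term, because the mean of two supplementary angles is a right angle (Theorem \ref{thm:gap}). The growth rate is finally identified with the volume by the Schl\"afli formula, as in \cite{AI}.

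\section{Quantum binomials}
\subsection{Notation}
Throughout, $s=N-1$, $q^x=e^{i\pi x/N}$, and $\{x\}=2\sin\frac{\pi x}N$. For $x\in\C$ and an integer $0\le a\le s$ put
\[
(x)_a=\{x\}\{x+1\}\cdots\{x+a-1\},\qquad \{a\}!=(1)_a,\qquad \qb xa=\frac{(x-a+1)_a}{\{a\}!},
\]
and let $(x)_{-a}=1/(x-a)_a$. Note that $\{N-x\}=\{x\}$. The double sine function extends $\{x\}!$ to a meromorphic function such that
\[
\{x\}!=\{x\}\,\{x-1\}!,\qquad \{x\}!\,\{s-x\}!=N .
\]
Its poles are the negative integers and its zeros are the integers $\ge N$. Let $\Lambda(\varphi)=-\int_0^\varphi\log|2\sin u|\,du$ be the Lobachevsky function. Locally uniformly in the strip $0<\Re\varphi<\pi$, to which $\Lambda$ extends holomorphically, one has
\begin{equation}\label{eq:stirling}
\{s\varphi/\pi\}!=\sqrt N\,e^{-s\Lambda(\varphi)/\pi}\,(g(\varphi)+o(1)),
\end{equation}
where $g$ is holomorphic and has no zeros. See \cite{KK} and \cite[Appendix A]{AK} for these facts.

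We need two elementary estimates. First, for every $\eta>0$ there is $\delta>0$ such that, for large $N$,
\begin{equation}\label{eq:bound}
\left|\qb z{s\varphi/\pi}\right|\le\exp\frac s\pi\big(\Lambda(\varphi)+\Lambda(x-\varphi)-\Lambda(x)+\eta\big)
\end{equation}
whenever $x,\varphi\in[0,\pi]$, $s\varphi/\pi\in\Z$, and $z\in\C$ satisfies $|z-sx/\pi|\le\delta s$. Indeed, the logarithm of the numerator is bounded by a Riemann sum for $\log(|2\sin u|+O(\delta))$, and that of the denominator is a Riemann sum for $\log|2\sin u|$. Second,
\begin{equation}\label{eq:mid}
\Lambda(\varphi+x)+\Lambda(\varphi-x)\le2\Lambda(\varphi)\qquad\text{for }0\le\varphi\le\tfrac\pi2\text{ and all }x\in\R,
\end{equation}
and the inequality is strict if $0<\varphi<\frac\pi2$ and $x\notin\pi\Z$. This holds because the left hand side is the integral of $-\log|2\sin u|$ over the interval of length $2\varphi$ centered at $x$.

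\subsection{Regge symmetries}
Let $\vt_1,\dots,\vt_d$ be complex numbers such that $m=\vt_1+\dots+\vt_d-s$ belongs to $\{0,\dots,s\}$. We call them \emph{angles}, with $s$ in the role of $\pi$. Define a homogeneous polynomial of degree $m$ by
\[
R(\vt_1,\dots,\vt_d;X_1,\dots,X_d)=\sum_{a_1+\dots+a_d=m}\ \prod_{i=1}^d\qb{\vt_i}{a_i}X_i^{a_i}.
\]
This is the coefficient of $u^m$ in $\prod_iB_{\vt_i}(uX_i)$, where $B_\vt(z)=\sum_{a=0}^s\qb\vt az^a$. For an integer $0\le K\le s$ we also write
\[
B_K(X,X')=X'^KB_K(X/X')=\prod_{j=0}^{K-1}(X'+q^{K-1-2j}X),\qquad B_{-K}(X,X')=B_K(X,X')^{-1}.
\]
These functions are symmetric in $X$ and $X'$.

\begin{lem}\label{lem:regge}
\begin{enumerate}
\item Modulo $u^N$, the product $\prod_iB_{\vt_i}(uX_i)$ depends only on the two unordered collections $(X_iq^{\vt_i})_i$ and $(X_iq^{-\vt_i})_i$.
\item Let $m,K\ge0$ be integers with $m+K\le s$, and let $\beta+\gamma+K=s$. Then, with $X=(X_1,X_2,X_3)$,
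\[
R(m,\beta+K,\gamma+K;X)=\frac{(\beta+1)_K}{(m+1)_K}\,B_K(X_2,X_3)\,R(m+K,\beta,\gamma;X).
\]
\item Let $l,l'\ge0$ be integers with $l+l'=s$, and let $\delta\in\C$ be small. Then
\begin{multline*}
R(l+\delta,l'-\delta,l';X_h,X_f,X_g)\,R(l'-\delta,l,l+\delta;X_{h'},X_f,X_g)\\
=\sum_{t=0}^s\frac{N\,R(t,s-t,t-\delta,s-t+\delta;X_h,X_f,X_{h'},X_g)}{\{t\}!\,\{t-\delta\}!\,\{l+\delta-t\}!\,\{l'-t\}!}.
\end{multline*}
\end{enumerate}
\end{lem}

Part (1) is a form of the Regge symmetry of $3j$-symbols. Part (2) is Heine's transformation. Part (3) is the transformation of Sears, which underlies the Regge symmetry of $6j$-symbols. The details are postponed to Section \ref{sec:last}.

For $t\in\{0,\dots,s\}$ and $l\in\C$ put
\begin{gather*}
R_t=R(t,s-t,t,s-t;X_h,X_f,X_{h'},X_g),\\
b_t(l)=\qb lt\qb{s-l}t=\frac N{\{t\}!^2\,\{l-t\}!\,\{s-l-t\}!},\qquad E(l)=\sum_{t=0}^sb_t(l)R_t .
\end{gather*}
For $l\in\{0,\dots,s\}$, $l'=s-l$, and $\alpha=(\alpha_f,\alpha_g,\alpha_h,\alpha_{h'})\in\C^4$ put
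\begin{equation}\label{eq:Phi}
\begin{split}
\Phi_l(\alpha)={}&R(l+\alpha_f-\alpha_g,\ l'+\alpha_g-\alpha_h,\ l'+\alpha_h-\alpha_f;\ X_h,X_f,X_g)\\
&\times R(l'+\alpha_g-\alpha_f,\ l+\alpha_f-\alpha_{h'},\ l+\alpha_{h'}-\alpha_g;\ X_{h'},X_g,X_f).
\end{split}
\end{equation}

\begin{lem}\label{lem:first}
One has $\Phi_l(0)=E(l)$ and $\Phi_l(\alpha)-\Phi_{l'}(\alpha)=(\alpha_f-\alpha_g)\,\partial_lE(l)+O(|\alpha|^2)$.
\end{lem}
\begin{proof}
The first claim is Lemma \ref{lem:regge}(3) with $\delta=0$. As $E(l)=E(l')$, it remains to check the derivative at $\alpha=0$ in four independent directions. Adding a constant to all coordinates of $\alpha$ changes nothing.

Let $\alpha_f=\alpha_h=\delta$ and $\alpha_g=\alpha_{h'}=0$. Expand $\Phi_l$ and $\Phi_{l'}$ by Lemma \ref{lem:regge}(3). The same polynomials occur in both expansions, and the coefficients differ by
\[
\frac N{\{t\}!\,\{t-\delta\}!}\left(\frac1{\{l+\delta-t\}!\,\{l'-t\}!}-\frac1{\{l-t\}!\,\{l'+\delta-t\}!}\right)=\delta\,\partial_lb_t(l)+O(\delta^2).
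\]

Now let only $\alpha_h=\delta$ be nonzero, and assume without loss of generality that $K=l-l'\ge0$. Lemma \ref{lem:regge}(2), applied to both factors, gives $\Phi_{l'}=\frac{(l'-\delta+1)_K}{(l'+1)_K}\Phi_l$. Since $\{N-x\}=\{x\}$, the fraction is even in $\delta$. Hence $\Phi_l-\Phi_{l'}=O(\delta^2)$. The direction $\alpha_{h'}$ is treated in the same way.
\end{proof}

\section{The Kashaev invariant}
\subsection{Two graphs}
Take a diagram as in Theorem \ref{thm:main}. Shrinking each twist region to a point gives a $4$-valent graph $G$ on the sphere, with $n$ vertices and $n+2$ faces. At a vertex $v$ we call $f,g$ the faces along the two \emph{sides} of the twist region and $h,h'$ the faces at its two \emph{ends}, so that $h,f,h',g$ is the counterclockwise order. Let $\tau_v$ be the signed number of crossings at $v$.

Stretch each vertex $v$ to an edge, again called $v$, that separates $f$ from $g$. This gives a trivalent graph $\Gamma$ with the same faces. Let $M$ be the complement of the link obtained from $L$ by encircling each twist region with an unknot. We use the following facts, see \cite[Appendix]{La}, \cite[Section 2]{FP}, \cite{Pu}. The graph dual to $\Gamma$ is a simplicial triangulation of the sphere. It is the tangency graph of a packing of discs $D_f$. The circles of the packing, together with the circles orthogonal to the mutually tangent triples, bound the faces of a right-angled ideal polyhedron $P$. The manifold $M$ is hyperbolic and is glued from two copies of $P$. Put $V=\Vol(P)$.

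For a given $n$ there are finitely many pairs $(G,\Gamma)$. So we fix one, and prove the theorem for all $|\tau_v|$ sufficiently large.

Choose an edge $e_0$ of $G$. Call its two endpoints and its two adjacent faces \emph{outer}, and all other vertices and faces \emph{inner}. Assign a variable $X_f$ to each face. For a polynomial $F$ in these variables put
\[
\langle F\rangle=\text{the coefficient in $F$ of the monomial }\prod_{f\text{ inner}}X_f^s .
\]
In products over $v$, each factor is written in the variables of the four faces at $v$.

\subsection{Diagrams without crossings}
We use the skein theory of \cite{KL}, with loop value $-q-q^{-1}$. Cut the diagram at $e_0$ and color all strands by the Jones--Wenzl projector $p$ on $s$ strands. The result is a multiple of $p$, and the multiplier is called the \emph{value} of the diagram. It equals $J_N(L)$ up to a factor of modulus $1$.

Let $T_t$ be the box with four legs, each carrying $p$, in which $t$ arcs run along each side and $s-t$ arcs turn back at each end.

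\begin{lem}\label{lem:planar}
The diagram with the box $T_{t_v}$ at each vertex $v$ of $G$ has the value $\langle\prod_vR_{t_v}\rangle$.
\end{lem}
\begin{proof}
Draw $G$ in the plane so that the two halves of $e_0$ run off vertically upwards and downwards. We use the standard model in which one sums over the orientations of all strands, and an oriented arc with total turning $\omega$ has the weight $q^{s\omega/2\pi}$. A loop then gets $q^s+q^{-s}=-q-q^{-1}$.

Cut every edge at its projector. Looking away from a vertex, number the strands of a half-edge from right to left, and let $\sigma_i=1$ or $-1$ according as the $i$-th strand points outwards or inwards. To \emph{label} the half-edge by $x\in\R$ means to pair it with the vector
\[
\psi_x(\sigma)=\prod_{i=1}^sq^{\sigma_ix_i},\qquad x_i=x+\frac{s+1-2i}4 .
\]
An arc that enters with the parameter $x'_j$, turns by $\omega$, and leaves with the parameter $x_i$ contributes, after summing over its orientations,
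\begin{equation}\label{eq:arc}
\Big\{\frac{s\omega}{2\pi}+x_i-x'_j+\frac N2\Big\}.
\end{equation}
For an arc that joins two neighboring strands of one half-edge this is $\{N\}=0$. The vectors with a given $\sum\sigma_i=2j-s$ that are killed by all such arcs form a line, spanned by the corresponding component $\psi^{j}$ of $\psi_0$. The projector $p$ preserves $\sum\sigma_i$, and both $p$ and its transpose project onto the span of the $\psi^j$. As $\sum_\sigma\psi^j(\sigma)^2=\qb sj=1$, we obtain
\[
p=\sum_{j=0}^s\psi^j\otimes\psi^j=\frac1N\sum_{x\in x^0+\Z/N}\psi_x\otimes\psi_{-x}\qquad\text{for every }x^0\in\R .
\]
The vector $\psi_{-x}$ is the label $x$ seen from the other end of the edge. Thus we have to sum over one label on each of the $2n-1$ edges other than $e_0$, with the factor $N^{1-2n}$. We give both halves of $e_0$ the same fixed label. This multiplies the value of the diagram by $\sum_\sigma\psi_x(\sigma)\psi_{-x}(\sigma)=N$.

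Traverse a corner $c$ from cut to cut with its face on the left. Let $\omega_c$ be the turning and $x',x$ the labels at the start and the finish. Put $a_c=\frac{s\omega_c}{2\pi}+x-x'$. The corner contains $s-\vt_c$ arcs, where $\vt_c=t_v$ at the ends and $\vt_c=s-t_v$ at the sides. By \eqref{eq:arc} they contribute $(a_c+1)_{s-\vt_c}$. The sum of the $\omega_c$ is $2\pi$ around each vertex and each inner face, and $0$ along each outer face. Therefore
\begin{equation}\label{eq:sums}
\sum_{c\in v}a_c=s,\qquad\sum_{c\in f}a_c=s\ \text{ for inner }f,\qquad\sum_{c\in f}a_c=0\ \text{ for outer }f.
\end{equation}
The corners are the edges of the medial graph of $G$, and the difference of two solutions of \eqref{eq:sums} is a cocycle on the sphere. So every solution comes from labels that are unique up to a common constant. The system has an integer solution, because the incidence graph of vertices and faces is connected and both right hand sides add up to $ns$. Take the corresponding labels as $x^0$. Then we sum over all integer solutions of \eqref{eq:sums} modulo $N$.

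A term is nonzero only if every $a_c$ has a representative in $[0,\vt_c]$. These representatives satisfy \eqref{eq:sums} exactly. Indeed, their sum at a vertex is at most $2s<s+N$, so it equals $s$. Their sum in each of the $n$ inner faces is at least $s$, and this exhausts the total $ns$. (A similar count for Kashaev's $R$-matrix appears in \cite{Yo}.) The term is $N$-periodic in each label, so we may compute it from these representatives. Finally, $(a_c+1)_{s-\vt_c}=\{s-\vt_c\}!\qb{\vt_c}{a_c}$, and the product of the four factors $\{s-\vt_c\}!$ at a vertex is $N^2$. The powers of $N$ cancel, and the lemma follows.
\end{proof}

\subsection{Twists}
Define an entire function of $l=(l_v)\in\C^n$ by
\[
Z(l)=\Big\langle\prod_vE(l_v)\Big\rangle .
\]
It does not depend on the $\tau_v$. For a set $A$ of vertices write $\partial_A=\prod_{v\in A}\partial/\partial l_v$.

\begin{lem}\label{lem:kashaev}
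With $\partial_G$ denoting the derivative in all $n$ variables, one has
\[
|J_N(L)|=\Big(\frac N{4\pi}\Big)^n\Bigg|\sum_{l\in\{0,\dots,s\}^n}\partial_G\Big(Z(l)\prod_v\{2l_v+1\}\,q^{\tau_v(l_v-s/2)^2}\Big)\Bigg| .
\]
\end{lem}
\begin{proof}
We expand a twist in the boxes $T_t$, in the spirit of \cite{Ma}. Replace for a moment $\pi/N$ by a generic number $\hbar$ nearby. Two strands of color $s$ fuse into the colors $2l$, $0\le l\le s$. Up to a factor of modulus $1$ independent of $l$, a row of $\tau$ crossings acts on the color $2l$ by $((-1)^lq^{l(l+1)})^\tau$, or equivalently by
\[
F=\exp\Big(i\tau\hbar\big(l+\tfrac12-\tfrac\pi{2\hbar}\big)^2\Big).
\]
This fixes our convention for the sign of $\tau$. Put $\lambda_l=2\cos\hbar(2l+1)$. Then $F$ is a holomorphic function of $\lambda=\lambda_l\in\C\setminus[2,\infty)$. The box $T_t$ acts by zero if $l>t$, and otherwise by the ratio of the theta graphs with the colors $(s,s,2l)$ and $(t,t,2l)$. By the formula for theta graphs \cite{KL}, in both cases it acts by
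\[
\Big(\frac{\{s\}!}{\{t\}!}\Big)^2\prod_{j=t+1}^s(\lambda_j-\lambda_l),\qquad\text{where }\lambda_j-\lambda_l=\{l-j\}\{l+j+1\}.
\]
Newton's interpolation formula shows that the twist equals $\sum_tc_tT_t$ with
\[
c_t=\Big(\frac{\{t\}!}{\{s\}!}\Big)^{-2}\frac{(-1)^{s-t}}{2\pi i}\oint\frac{F\,d\lambda}{\prod_{j=t}^s(\lambda-\lambda_j)}
\]
once the normalization is read off from the theta graphs: their ratio is
\[
(-1)^{s-t}\,\frac{\{s+l+1\}!\,\{s-l\}!\,\{t\}!^2}{\{t+l+1\}!\,\{t-l\}!\,\{s\}!^2},
\]
so that the prefactor of the product $\prod_{j>t}(\lambda_j-\lambda_l)$ in the eigenvalue of $T_t$ is $(\{t\}!/\{s\}!)^2$, the reciprocal of the one displayed first, and $(\{s\}!/\{t\}!)^2$ is the prefactor in $c_t$.

Now return to $\hbar=\pi/N$. Then $\{s\}!=N$, $\prod_{j=0}^s(\lambda_l-\lambda_j)=4\sin^2\pi l$, and $\prod_{j<t}(\lambda_j-\lambda_l)=\{t\}!^2\,b_t(l)$ for all complex $l$. The strip $-\frac12<\Re l<N-\frac12$ covers the slit $\lambda$-plane twice, and $d\lambda=-\frac{2\pi}N\{2l+1\}\,dl$. Hence
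\[
c_t=\frac{(-1)^sN^2}{2\pi i}\oint\frac{F\,b_t\,d\lambda}{4\sin^2\pi l}=(-1)^{N}\frac N{4\pi}\sum_{l=0}^s\partial_l\big(F\,b_t(l)\,\{2l+1\}\big).
\]
It remains to apply Lemma \ref{lem:planar}.
\end{proof}

\section{Supplementary angles}
Assign a complex number $\alpha_f$ to each face. For $l\in\{0,\dots,s\}^n$ put
\[
Y(l,\alpha)=\Big\langle\prod_v\Phi_{l_v}(\alpha)\Big\rangle .
\]
The two factors in \eqref{eq:Phi} belong to the two endpoints of the edge $v$ of $\Gamma$. Thus every corner of $\Gamma$ carries an angle $\vt$, and $Y=\langle\prod_wR(\vt_w)\rangle$, where $w$ runs over the vertices of $\Gamma$. Passing from $(l,\alpha)$ to $(s-l,-\alpha)$ replaces every angle $\vt$ by its supplement $s-\vt$.

\begin{thm}\label{thm:suppl}
Suppose that the $\alpha_f$ are distinct and of size $O(N^{-2})$. Then, uniformly in $l$,
\[
|Y(s-l,-\alpha)|=(1+O(N^{-1}))\,|Y(l,\alpha)| .
\]
\end{thm}

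In the background is the symmetry of the graph invariants of Costantino and Murakami \cite{CM} under a simultaneous change of sign of all colors. We give a direct proof.

\begin{proof}
Number the faces at a vertex $w$ counterclockwise by $i\in\Z/3$, and let $m=\vt_1+\vt_2+\vt_3-s$. To the half-edge between the faces $i$ and $i+1$ assign
\[
\kappa_i=s-\vt_i-\vt_{i+1}=\vt_{i+2}-m .
\]
By \eqref{eq:Phi}, $\kappa_i=\alpha_i-\alpha_{i+1}$ on the edges of $G$, while on an edge $v$ one adds $\pm(2l_v-s)$ to this. The two halves of every edge carry opposite numbers, and these are not integers.

\emph{A finite set of points.} Modulo $\Z$, the numbers $(s-\kappa_i)/2$ form a cocycle on the triangulation dual to $\Gamma$. Hence there are $x_f\in\C$ such that all numbers
\begin{equation}\label{eq:nu}
x_i-x_{i+1}+\frac{s-\kappa_i}2
\end{equation}
are integers. Consider the points $X_f=q^{2x_f}$ obtained by changing the $x_f$ by arbitrary integers. If $F$ is a homogeneous polynomial of degree $ns$, then $\langle F\rangle$ is the mean of $F\prod_{f\text{ inner}}X_f^{-s}$ over these points. Indeed, the mean picks out the monomials with exponents $\equiv s$ modulo $N$ at the inner faces and $\equiv0$ at the outer faces, and there is only one of degree $ns$. So it suffices to show that
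\begin{equation}\label{eq:prop}
\prod_wR(s-\vt_w)=\Omega\prod_wR(\vt_w)
\end{equation}
at all these points, where $\Omega$ is independent of the point and $|\Omega|=1+O(N^{-1})$.

\emph{The Regge symmetry.} Fix a point, and let $\nu_i\in\{0,\dots,s\}$ be the residue of \eqref{eq:nu} modulo $N$. The numbers $\nu$ on the two halves of an edge add up to $s$. Put
\[
U_i=X_iq^{\vt_i-\nu_i}=X_{i+1}q^{\nu_i-\vt_{i+1}} .
\]
Lemma \ref{lem:regge}(1) gives, modulo $u^N$,
\begin{equation}\label{eq:swap}
\prod_iB_{\vt_i}(uX_i)\equiv\prod_iB_{\nu_i}(uU_i),\qquad\prod_iB_{s-\vt_i}(uX_i)\equiv\prod_iB_{s-\nu_i}(uU_i).
\end{equation}
The sum $\nu_1+\nu_2+\nu_3$ is congruent to $m+s$ modulo $N$, so it is $m-1$, $m+s$, or $m+s+N$. In the first case $R(\vt_w)=0$, because the first product in \eqref{eq:swap} has degree less than $m$. In the third case $R(s-\vt_w)=0$ for the same reason. Summed over all $w$, both $\nu_1+\nu_2+\nu_3$ and $m+s$ give $3ns$. So the first case occurs somewhere if and only if the third does, and then both sides of \eqref{eq:prop} vanish.

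Assume from now on that $\nu_1+\nu_2+\nu_3=m+s$ at every vertex. Then $\nu_i-(s-\kappa_i)/2$ is a cocycle, and after changing the $x_f$ by multiples of $N$ we may assume that \eqref{eq:nu} equals $\nu_i$. By \eqref{eq:swap}, $R(\vt;X)=R(\nu;U)$ and $R(s-\vt;X)=R(s-\nu;U)$.

\emph{Three flips.} Put $K_i=\nu_i-m$. The flip $(\nu_1,\nu_2,\nu_3)\mapsto(m,s-\nu_3,s-\nu_2)$ changes the sign of $K_1$ and preserves $K_2$ and $K_3$. By Lemma \ref{lem:regge}(2), read backwards if $K_1<0$, it multiplies $R(\nu;U)$ by $B_{K_1}(U_2,U_3)$ and by the number $N\{m\}!/\prod_i\{\nu_i\}!$. The flip turns this number into its reciprocal. The three flips together take $\nu$ to $s-\nu$, so
\[
R(s-\nu;U)=\frac{N\{m\}!}{\prod_i\{\nu_i\}!}\prod_iB_{K_i}(U_{i+1},U_{i+2})\cdot R(\nu;U).
\]
Express $U_{i+1}$ and $U_{i+2}$ through $X_{i+2}$. As $K_i=s-\nu_{i+1}-\nu_{i+2}$, the $j$-th linear factor of $B_{K_i}$ becomes $U_{i+2}(1-q^{-2(\vt_{i+2}+j+1)})$. For either sign of $K_i$ this gives
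\[
B_{K_i}(U_{i+1},U_{i+2})=(\sqrt{-1}\,X_{i+2})^{K_i}\,q^{-K_i\nu_{i+2}-K_i(K_i+1)/2}\,\frac{(\kappa_i+1)_{\nu_i}}{(\kappa_i+1)_m}.
\]
The three explicit exponents of $q$ add up to $-\frac12(\sum K_i)^2-(m+\frac12)\sum K_i$, and $\sum K_i=s-2m$ is independent of the point. Moreover, $2\sum x_{i+2}K_i=\sum\kappa_i(x_i+x_{i+1})$ by \eqref{eq:nu}. Thus, up to a constant of modulus $1$, the passage from $R(\vt_w)$ to $R(s-\vt_w)$ is the multiplication by
\[
\frac{N\{m\}!}{\prod_i(\kappa_i+1)_m}\cdot\prod_i\frac{(\kappa_i+1)_{\nu_i}}{\{\nu_i\}!}\,q^{\kappa_i(x_i+x_{i+1})}.
\]

\emph{Cancellation.} On the two halves of an edge the powers of $q$ cancel, and
\begin{equation}\label{eq:edge}
\frac{(\kappa+1)_\nu}{\{\nu\}!}\cdot\frac{(1-\kappa)_{s-\nu}}{\{s-\nu\}!}=\frac{(\kappa+1)_s}N
\end{equation}
does not depend on $\nu$. This proves \eqref{eq:prop} with
\[
|\Omega|=\Bigg|\prod_{\text{edges}}\frac{(\kappa+1)_s}N\prod_w\frac{N\{m\}!}{\prod_i(\kappa_i+1)_m}\Bigg|.
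\]
The degrees at the two endpoints of an edge $v$ are $m$ and $s-m$. So by \eqref{eq:edge} the three factors containing the number $\kappa$ of this edge cancel. Since $\{m\}!\{s-m\}!=N$, what remains is a product of a bounded number of factors $((\kappa+1)_a/\{a\}!)^{\pm1}$ with $\kappa=O(N^{-2})$. Each of them is $1+O(N^{-1})$.
\end{proof}

\section{Circle packings}
From now on the tangency point of the two outer discs is placed at $\infty$, and we use the variables
\[
\zeta_v=\frac\pi s\Big(l_v-\frac s2\Big).
\]
A \emph{half-arc} of a circle is half the angular measure of an arc, and is zero for a line. By Milnor's formula \cite[Chapter 7]{Th}, the cone from $\infty$ over an ideal polygon whose sides cut off the half-arcs $\varphi_i$ has the volume $\sum\Lambda(\varphi_i)$.

\subsection{Away from the middle color}
\begin{thm}\label{thm:gap}
For every $\varepsilon>0$ there is $\eta>0$ such that the following holds for large $N$. If $l\in\{0,\dots,s\}^n$ and $\max_v|\zeta_v|\ge\varepsilon$, then $|\partial_AZ(l)|\le e^{s(V-\eta)/\pi}$ for every set $A$ of vertices.
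\end{thm}
\begin{proof}
Fix distinct real numbers $\alpha_f$. By Lemma \ref{lem:first}, the coefficient of $z^{|A|}$ in the entire function
\[
\Big\langle\prod_{v\in A}\big(\Phi_{l_v}(z\alpha)-\Phi_{s-l_v}(z\alpha)\big)\prod_{v\notin A}\Phi_{l_v}(z\alpha)\Big\rangle
\]
is $\partial_AZ(l)\prod_{v\in A}(\alpha_f-\alpha_g)$. Replacing $l_v$ by $s-l_v$ preserves $|\zeta_v|$. By Cauchy's estimate on the circle $|z|=N^{-2}$ and Theorem \ref{thm:suppl}, it is therefore enough to show that
\begin{equation}\label{eq:product}
|Y(l,z\alpha)\,Y(s-l,-z\alpha)|\le e^{s(2V-\eta)/\pi}
\end{equation}
on this circle, for some $\eta>0$.

The product in \eqref{eq:product} has polynomially many terms. Rescale all angles and exponents by $\pi/s$, and let $\vt_c\in[0,\pi]$ now denote the angles for $z=0$. By \eqref{eq:bound}, each term is at most $\exp\frac s\pi(\Sigma+o(1))$ in modulus, where
\[
\Sigma=\sum_c\big(\Lambda(a_c)+\Lambda(a'_c)+\Lambda(\vt_c-a_c)+\Lambda(\pi-\vt_c-a'_c)\big).
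\]
Here $c$ runs over the corners of $\Gamma$. The families $a$ and $a'$ are nonnegative, vanish in the outer faces, and add up to $\pi$ in each inner face. At an endpoint of the edge $v$ one of them adds up to $\frac\pi2+\zeta_v$, and the other to $\frac\pi2-\zeta_v$. By compactness it suffices to prove that $\Sigma<2V$ for all such real data with $\zeta\ne0$.

The mean $\bar a=(a+a')/2$ satisfies the same conditions with the sum $\frac\pi2$ at every vertex. In particular $0\le\bar a_c\le\frac\pi2$, and \eqref{eq:mid} gives
\begin{equation}\label{eq:mean}
\Sigma\le2\sum_c\Big(\Lambda(\bar a_c)+\Lambda\big(\tfrac\pi2-\bar a_c\big)\Big).
\end{equation}
The sum on the right is the well-known functional of circle packings, see \cite{BS}. Its partial derivatives are $-\log\tan\bar a_c$, so it is strictly concave.

For the corner $c$ of a face $f$ at a vertex $w$, let $a^0_c$ be the half-arc of $\partial D_f$ between the two tangency points at $w$. The family $a^0$ satisfies the conditions imposed on $\bar a$. In the outer faces and at the endpoints of $e_0$ these conditions leave no freedom. At every other corner $\tan a^0_c=r_w/r_f$, where $r_f$ is the radius of $D_f$ and $r_w$ is the radius of the orthogonal circle at $w$. Hence $a^0$ is a critical point, and so it is the unique maximum. By Milnor's formula, applied to the faces of $P$, the maximum equals $V$.

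Thus $\Sigma\le2V$. In the case of equality, $\bar a=a^0$ and \eqref{eq:mean} is an equality term by term. Every edge $v$ has an endpoint that does not lie on $e_0$. All three numbers $a^0_c$ there are less than $\frac\pi2$. So $a_c=a'_c$ at these corners, by the strict form of \eqref{eq:mid} if $a_c^0>0$ and trivially if $a_c^0=0$. Consequently $\zeta_v=0$.
\end{proof}

\begin{rem}
The numbers $\vt_c-a_c$ may be negative. For $\alpha=0$ the corresponding terms vanish, but they contribute to the derivatives, and they destroy the concavity of the exponent of a single sum $Y$. The point of taking the product is that \eqref{eq:mid} restricts only the mean of the two arguments.
\end{rem}

\subsection{Near the middle color}
Here we work with the graph $G$. Write out the definition of $Z$ and rescale the summation indices by $\pi/s$. The terms are then indexed by the \emph{states} $(a,t)$ with coordinates in $\frac\pi s\Z$. A state consists of numbers $t_v\in[0,\pi]$ and $a_c\in[0,\vt_c]$, where $\vt_c=t_v$ at the ends and $\vt_c=\pi-t_v$ at the sides, that satisfy \eqref{eq:sums} with $\pi$ in place of $s$. Put $y_c=\vt_c-a_c$. These numbers also add up to $\pi$ at each vertex. In the unscaled variables the term of $Z$ is
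\begin{equation}\label{eq:term}
N^{3n}\Big/\Big(\prod_c\{a_c\}!\,\{y_c\}!\,\prod_v\{t_v\}!^2\,\{l_v-t_v\}!\,\{s-l_v-t_v\}!\Big),
\end{equation}
and its exponent is
\[
S(a,t;\zeta)=\sum_c\big(\Lambda(a_c)+\Lambda(y_c)\big)+\sum_v\Big(2\Lambda(t_v)+\Lambda\big(\tfrac\pi2+\zeta_v-t_v\big)+\Lambda\big(\tfrac\pi2-\zeta_v-t_v\big)\Big).
\]
Some coordinates vanish in every state: the $a_c$ at the $k$ corners of the outer faces, and the $y_c$ at the four corners between an outer vertex and an inner face. The dual triangulation stays connected when the two outer faces are deleted, so the remaining $2n$ equations \eqref{eq:sums} have rank $2n-1$. The $t_v$ at the outer vertices are determined by $a$. Thus the states lie in an affine space of dimension
\[
d=(4n-k)-(2n-1)+(n-2)=3n-k-1 .
\]

For small $\zeta_v\ge0$ deform the packing so that, for each $v$, the discs $D_f$ and $D_g$ overlap in a lens of angle $2\zeta_v$, while all other tangencies persist. Such a pattern exists and depends continuously on $\zeta$ by the Andreev--Thurston theorem \cite[Chapter 13]{Th}, \cite{MR}. Together with the orthogonal circles it defines a polyhedron $P(\zeta)$. The ideal vertex $D_f\cap D_g$ of $P$ opens up into an edge of $P(\zeta)$ with the dihedral angle $2\zeta_v$. Denote the length of this edge by $\ell_v(\zeta)$.

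\begin{lem}\label{lem:critical}
On the set of states with all $t_v\le\frac\pi2$, the function $S(\,\cdot\,;0)$ has a unique maximum, which is interior and nondegenerate. Let $W(\zeta)$ be the nearby critical value of $S(\,\cdot\,;\zeta)$, for small $\zeta\in\C^n$. Then $W$ is holomorphic and even in each variable, its Hessian at $0$ is negative definite, $W(0)=V$, and
\[
\frac{\partial W}{\partial\zeta_v}=-\ell_v(\zeta)\qquad\text{for small }\zeta\in[0,\infty)^n .
\]
\end{lem}
\begin{proof}
Let $\zeta\ge0$ be small. For a fixed $v$, send the common points of $\partial D_f$ and $\partial D_g$ to $0$ and $\infty$. Then $D_h$ and $D_{h'}$ are inscribed in a wedge of angle $2\zeta_v$. If $\zeta_v=0$, send the tangency point to $\infty$ and obtain a strip instead. The four points of contact are the vertices of an isosceles trapezoid. On its circumscribed circle the legs cut off equal half-arcs $t_v$, and the bases cut off the half-arcs $\frac\pi2\pm\zeta_v-t_v$. Hence
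\begin{equation}\label{eq:trapezoid}
\chi_v=\frac{\sin^2t_v}{\sin(\frac\pi2+\zeta_v-t_v)\sin(\frac\pi2-\zeta_v-t_v)},\qquad e^{\ell_v}=\frac{\sin(\frac\pi2+\zeta_v-t_v)}{\sin(\frac\pi2-\zeta_v-t_v)},
\end{equation}
where the cross-ratio $\chi_v$ is the product of the legs divided by the product of the bases.

Let $D_v$ be the exterior of the circumscribed circle. It meets $D_f$ and $D_g$ in lenses of angle $\pi-t_v$, and $D_h$ and $D_{h'}$ in lenses of angle $t_v$. For $\zeta=0$ all other discs lie between $D_h$ and $D_{h'}$. So, for small $\zeta$, the tangency points of the edges of $G$ not incident to $v$ lie outside the closure of $D_v$.

Return to the normalization in which $e_0$ corresponds to $\infty$. For the corner $c$ of a face $f$ at $v$, let $a_c$ and $y_c$ be the half-arcs of $\partial D_f$ and $\partial D_v$ that bound the lens $D_f\cap D_v$. Their sum is the angle $\vt_c$ of the lens. At the four corners next to $e_0$ both circles are lines, and there we put $a_c=0$, $y_c=\vt_c$; these corners contribute zero to $S$ in every state. We have defined a state in which all coordinates that are not forced to vanish are positive.

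For a corner not next to $e_0$ let $d_c$ be the chord of its lens. Then $2\sin a_c=d_c/r_f$ if $f$ is inner, and $2\sin y_c=d_c/r_v$ if $v$ is inner, where $r$ denotes the radius. The radii drop out of the first variation, because the half-arcs of each circle have a fixed sum. We get
\[
d\sum_c\big(\Lambda(a_c)+\Lambda(y_c)\big)=-\sum_c\log d_c\cdot d\vt_c=\sum_v\log\chi_v\cdot dt_v ,
\]
where the infinite chords are omitted from the middle sum. By the first formula in \eqref{eq:trapezoid}, our state is a critical point of $S(\,\cdot\,;\zeta)$.

The function $\sum\Lambda(\varphi_i)$ is concave on the simplex $\varphi_i\ge0$, $\sum\varphi_i=\pi$, and with at least three terms its Hessian is negative definite in the interior. For three terms this is in \cite{Ri}, and the general case follows by cutting an inscribed polygon into triangles. Where all $t_v\le\frac\pi2$, the function $S(\,\cdot\,;0)$ is a sum of functions of this kind. Those with four terms involve all the $t_v$ and all the $y_c$ at inner vertices, and these coordinates determine the state. This proves the first claim.

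The function $W$ is even because $S$ is even in each $\zeta_v$, and its Hessian at $0$ is diagonal with the entries $\partial^2S/\partial\zeta_v^2=-2\tan t_v$. By the second formula in \eqref{eq:trapezoid}, $\partial W/\partial\zeta_v=\partial S/\partial\zeta_v=-\ell_v$. Finally, for $\zeta=0$ the planes over the circles $\partial D_v$ cut off $n$ quadrangular pyramids from $P$. By Milnor's formula, the second sum in $S$ is their total volume and the first sum is the volume of the rest. Hence $W(0)=V$.
\end{proof}

Choose $\varepsilon_0>0$ so small that the maximum in Lemma \ref{lem:critical} is still the unique maximum on the states with all $t_v\le\frac\pi2+\varepsilon_0$. Let $Z_0(l)$ be the part of the sum $Z(l)$ taken over these states.

\begin{lem}\label{lem:local}
Uniformly for $\zeta$ in a neighborhood of $0\in\C^n$ one has
\[
Z_0(l)=s^{(3-3n)/2}\,e^{sW(\zeta)/\pi}\,(H(\zeta)+o(1)),
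\]
where $H$ is holomorphic and has no zeros.
\end{lem}
\begin{proof}
Choose affine coordinates $x\in\R^d$, centered at the maximum, in which the sum runs over a translate of $\frac\pi s\Z^d$. Take a small cube around $0$ whose faces lie midway between lattice planes. By \eqref{eq:bound}, the terms outside the cube contribute $O(e^{s(V-\eta)/\pi})$ for some $\eta>0$ and all sufficiently small complex $\zeta$.

In a complex neighborhood of the cube, \eqref{eq:stirling} applies to all but $k+4$ of the $12n$ factorials in \eqref{eq:term}, and the others equal $1$. So the term is $s^{3n-(12n-k-4)/2}e^{sS/\pi}$ times a holomorphic function that converges to a function without zeros.

Apply the Abel--Plana formula in each coordinate. The sum over the cube becomes $(s/\pi)^d$ times the integral over the cube, plus integrals in which at least one $x_j$ runs along the upper or lower half of the boundary of a complex square, with a kernel $O(e^{-2s|\Im x_j|})$. Near $0$ one has $\Re S(x;0)\le V-\mu|\Re x|^2+O(|\Im x|^2)$ with $\mu>0$. Hence these additional integrals are also $O(e^{s(V-\eta)/\pi})$, if the cube, and then $\eta$ and $\zeta$, are small enough.

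With an error of the same kind we may translate the cube so that its center is the critical point of $S(\,\cdot\,;\zeta)$. On the translated cube $\Re S$ is strictly concave, and Laplace's method gives $s^{-d/2}e^{sW(\zeta)/\pi}$ times a factor with a nonzero holomorphic limit. The total power of $s$ is $3n-\frac{12n-k-4}2+\frac d2=\frac{3-3n}2$.
\end{proof}

\section{Volume}
For $0\le\beta\le2\pi$ put
\[
\Psi_\beta(\zeta)=W(\zeta)+i\sum_v(\tau_v\zeta_v^2+\beta\zeta_v).
\]
By Lemma \ref{lem:critical}, $\partial W/\partial\zeta_v=-2\zeta_vA_v(\zeta)$ with $A_v$ holomorphic and $A_v(0)>0$. The critical points of $\Psi_\beta$ are the solutions of
\[
\zeta_v=\frac{i\beta}{2(A_v(\zeta)-i\tau_v)} .
\]
If all $|\tau_v|$ are large, the right hand side is a contraction of a fixed neighborhood of $0$. So there is a unique solution $\zeta(\beta)$ in this neighborhood, and for $\beta>0$ it satisfies
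\begin{equation}\label{eq:saddle}
\zeta_v(\beta)=O(|\tau_v|^{-1}),\qquad0<\Im\zeta_v(\beta)=O(|\tau_v|^{-2}).
\end{equation}
Write $\Psi=\Psi_{2\pi}$ and $\zeta^*=\zeta(2\pi)$.

\begin{lem}\label{lem:volume}
If all $|\tau_v|$ are large, then $L$ is hyperbolic and $\Vol(\Sph^3\setminus L)=2\Re\Psi(\zeta^*)$.
\end{lem}
\begin{proof}
Let $u_v$ and $m_v$ be the complex lengths of the longitude and the meridian of the unknot that encircles $v$. By \cite{Th,NZ}, the $u_v$ are holomorphic coordinates on the space of small deformations of $M$ that keep the cusps of $L$ complete. The manifold $M$ and these coordinates depend only on the parities of the $\tau_v$. If $m_v=i\beta$ for all $v$, then the completion is a cone structure on $\Sph^3\setminus L$ in which the added unknots are geodesics of length $|\Re u_v|$ and cone angle $\beta$.

For small $\zeta_v>0$, glue two copies of $P(\zeta)$ in the same way as the two copies of $P$. That is, first double along the faces over the circles $\partial D_f$. This produces an arc of length $\ell_v$ and cone angle $4\zeta_v$ for each $v$. At each end of the arc there is a totally geodesic sphere with two cusps and one cone point. Identify these two spheres after $\tau_v$ half-turns, where a half-turn is the rotation by $2\zeta_v$. The cusps of $L$ remain complete, because they still come from tangency points. For this deformation
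\[
u_v=4i\zeta_v,\qquad m_v=\ell_v\mp2i\tau_v\zeta_v ,
\]
with the same sign for all $v$. Changing the signs of all $\tau_v$ replaces $L$ by its mirror image, which has the same volume, so we may assume that the sign is minus. By Lemma \ref{lem:critical} and analytic continuation,
\[
m_v=-\frac{\partial W}{\partial\zeta_v}-2i\tau_v\zeta_v\qquad\text{for all small }u=4i\zeta\in\C^n .
\]

Thus $\zeta(\beta)$ describes the cone structure with the angle $\beta$, and $\zeta^*$ describes the complete structure on $\Sph^3\setminus L$. The singular geodesics have the lengths $4\Im\zeta_v(\beta)$. By the Schl\"afli formula for cone manifolds \cite{Ho,HK}, the derivative of the volume with respect to $\beta$ is
\[
-\frac12\sum_v4\Im\zeta_v(\beta)=\frac d{d\beta}\,2\Re\Psi_\beta(\zeta(\beta)).
\]
As $\beta\to0$, the volume tends to $\Vol(M)=2V=2\Psi_0(0)$. Integration over $\beta$ proves the lemma.
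\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\varepsilon<\varepsilon_0$ so that on the polydisc $|\zeta_v|\le2\varepsilon$ Lemma \ref{lem:local} holds and the Hessian of $W$ has a negative definite real part. This choice is independent of the $\tau_v$. Put $\tau=\min|\tau_v|$. By \eqref{eq:saddle},
\[
\Re\Psi(\zeta^*)=V+O(\tau^{-1}).
\]
So every contribution of size $O(e^{s(V-\eta)/\pi})$, with $\eta>0$ independent of the $\tau_v$, is negligible once $\tau$ is large.

By Theorem \ref{thm:gap}, this applies to the terms of the sum in Lemma \ref{lem:kashaev} with $\max|\zeta_v|\ge\varepsilon$. In the other terms we may replace $Z$ by $Z_0$, because $b_t$ has a double zero at every integer $l$ with $0\le l,s-l<t$.

For a holomorphic function $F$ and an integer $l$, the derivative $\partial_lF$ is the residue of $\pi^2F/\sin^2\pi l$. Hence the remaining sum is an integral over a product of rectangles. We take them symmetric about $s/2$, with vertical sides on lines $\Re l_v\in\frac12+\Z$ and horizontal sides on the lines $\Im\zeta_v=\pm\Im\zeta_v^*$. The integrand, as a differential form, is invariant under each substitution $l_v\mapsto s-l_v$. So it is enough to integrate over the upper halves $\gamma_v$ of the rectangles. Up to a negligible error and a positive constant factor, $|J_N(L)|$ is the modulus of
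\begin{equation}\label{eq:integral}
(Ns)^n\int_{\prod\gamma_v}Z_0(l)\prod_v\frac{\{2l_v+1\}\,q^{\tau_v(l_v-s/2)^2}}{\sin^2\pi l_v}\,d\zeta_v .
\end{equation}

For large $N$ one has $|\sin\pi l_v|\ge1$ on $\gamma_v$. By \eqref{eq:saddle}, $\Re(i\tau_v\zeta_v^2)=O(\tau^{-1})$ there. If some $\zeta_v$ lies on a vertical side, then $\Re W(\zeta)\le V-\mu\varepsilon^2+O(\tau^{-2})$, with $\mu>0$ independent of the $\tau_v$. By Lemma \ref{lem:local}, this part of the integral is negligible.

On the horizontal sides, $1/\sin^2\pi l_v=\pm4e^{2is\zeta_v}(1+o(1))$ and $\{2l_v+1\}=-2\sin2\zeta_v+o(1)$. Thus the integrand is $\pm s^{(3-3n)/2}e^{s\Psi(\zeta)/\pi}$ times a function that converges uniformly, and the limit does not vanish at $\zeta^*$ because $\zeta^*_v\ne0$. The product of the horizontal sides passes through the critical point $\zeta^*$, and $\Re\Psi$ has a negative definite Hessian on it. By Laplace's method, the modulus of \eqref{eq:integral} is
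\[
(C+o(1))\,s^{2n}\,s^{(3-3n)/2}\,s^{-n/2}\,e^{s\Re\Psi(\zeta^*)/\pi}=(C+o(1))\,s^{3/2}e^{s\Re\Psi(\zeta^*)/\pi}
\]
with $C>0$. Lemma \ref{lem:volume} completes the proof.
\end{proof}

\section{Proof of Lemma \ref{lem:regge}}\label{sec:last}
\begin{proof}[Proof of part (1)]
Comparison of coefficients gives $(1+q^{-\vt}z)B_\vt(qz)\equiv(1+q^\vt z)B_\vt(z/q)$ modulo $z^N$. So the product $F(u)$ satisfies
\[
F(qu)\prod_i(1+X_iq^{-\vt_i}u)\equiv F(u/q)\prod_i(1+X_iq^{\vt_i}u),\qquad F(0)=1 .
\]
Since $q^a\ne q^{-a}$ for $0<a<N$, this determines $F$ modulo $u^N$.
\end{proof}

\begin{proof}[Proof of part (2)]
Put $Q_j(\beta,\gamma)=\sum_d\qb\beta{j-d}\qb\gamma dz^d$. Comparing the coefficients of $X_1^{m-j}$, we have to prove that
\[
Q_{j+K}(\beta+K,\gamma+K)=\frac{(\beta+1)_K}{(j+1)_K}\,B_K(z)\,Q_j(\beta,\gamma),\qquad0\le j\le m .
\]
We may assume that $\beta$ is generic. Let $F(a,b;c;z)=\sum_{d=0}^s\frac{(a)_d(b)_d}{\{d\}!\,(c)_d}z^d$. Heine's transformation \cite[(III.3)]{GR} with the base $q^2$ says that
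\[
F(a,b;c;z)\equiv B_{c-a-b}(-z)\,F(c-a,c-b;c;z)\pmod{z^N}.
\]
Take $c=\beta-j+1$, and use $\beta+\gamma+K=N-1$ and $(x+N)_d=(-1)^d(x)_d$. Then
\[
Q_{j+K}(\beta+K,\gamma+K)=\qb{\beta+K}{j+K}F(-j-K,\beta+1;c;-z),\quad Q_j(\beta,\gamma)=\qb\beta jF(\beta+K+1,-j;c;-z).
\]
The required identity follows, because both of its sides have degree at most $j+K\le s$.
\end{proof}

\begin{proof}[Proof of part (3)]
Let $p,r\in\C^4$ satisfy $p_1=0$, $r_1\in\{0,\dots,s\}$, and $\sum(r_i-p_i)=2s$. The sum
\[
\mathcal S(p,r)=\sum_{x=0}^{r_1}\prod_{i=1}^4\frac1{\{x-p_i\}!\,\{r_i-x\}!}
\]
is its first term times a terminating balanced ${}_4\phi_3$ series, with the upper parameters $q^{-2r_i}$ and the lower parameters $q^{2-2p_i}$, $i>1$. Apply the transformation of Sears \cite[(III.15)]{GR} that keeps $r_1$, $r_2$, $p_2$ fixed. After using $\{x\}!\{s-x\}!=N$, it takes the form
\begin{equation}\label{eq:sears}
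N^4\,\mathcal S(p',r')=\mathcal S(p,r)\prod_{i\le2<j}\{r_i-p_j\}!\,\{r_j-p_i\}!\,,
\end{equation}
where $(p',r')$ is obtained by adding $r_1+r_2-p_3-p_4-s$ to each of $p_3,p_4,r_3,r_4$.

Compare the coefficients of $X_h^aX_f^bX_{h'}^cX_g^d$, where $a+b+c+d=s$, for generic $\delta$. Both vanish if $a>l'$. Otherwise put
\[
p=(0,\ \delta-a,\ l'-a-b,\ d-l-\delta),\qquad r=(l'-a,\ s-a-b,\ l',\ d).
\]
The shift is $l+\delta-a-d$, so that
\[
p'=(0,\ \delta-a,\ c+\delta-a,\ -a),\qquad r'=(l'-a,\ s-a-b,\ s+\delta-a-d,\ l+\delta-a).
\]
On the left hand side of (3) let $x$ be the exponent of $X_g$ in the first factor, and on the right hand side let $x=t-a$. The two coefficients become
\[
\frac{N^3\,\mathcal S(p,r)}{\{a\}!\,\{c\}!\,\{l+\delta-a\}!\,\{l'-\delta-c\}!}\qquad\text{and}\qquad\frac{N^3\,\mathcal S(p',r')}{\{a\}!\,\{b\}!\,\{c\}!\,\{d\}!}.
\]
No integer argument of a factorial exceeds $s$ here, so all terms are finite. The eight arguments in the product \eqref{eq:sears} are
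\[
b,\quad d,\quad l,\quad l',\quad a+d-\delta,\quad s-a-d+\delta,\quad c+l+\delta,\quad l'+a-\delta .
\]
Hence this product equals $N^4\{b\}!\,\{d\}!\big/\big(\{l'-\delta-c\}!\,\{l+\delta-a\}!\big)$, and the two coefficients agree.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AI} A.~Akopyan and I.~Izmestiev, The Regge symmetry, confocal conics, and the Schl\"afli formula, \emph{Bull. London Math. Soc.} 51 (2019).
\bibitem{AK} J.~E. Andersen and R.~Kashaev, A TQFT from quantum Teichm\"uller theory, \emph{Comm. Math. Phys.} 330 (2014).
\bibitem{BS} A.~Bobenko and B.~Springborn, Variational principles for circle patterns and Koebe's theorem, \emph{Trans. Amer. Math. Soc.} 356 (2004).
\bibitem{CZ} Q.~Chen and S.~Zhu, On the asymptotic expansions of various quantum invariants II, preprint, 2023.
\bibitem{CGV} F.~Costantino, F.~Gu\'eritaud, and R.~van der Veen, On the volume conjecture for polyhedra, \emph{Geom. Dedicata} 179 (2015).
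\bibitem{CM} F.~Costantino and J.~Murakami, On the $SL(2,\C)$ quantum $6j$-symbols and their relation to the hyperbolic volume, \emph{Quantum Topol.} 4 (2013).
\bibitem{DL} P.~Doyle and G.~Leibon, 23040 symmetries of hyperbolic tetrahedra, arXiv:math/0309187.
\bibitem{FP} D.~Futer and J.~Purcell, Links with no exceptional surgeries, \emph{Comment. Math. Helv.} 82 (2007).
\bibitem{GR} G.~Gasper and M.~Rahman, \emph{Basic Hypergeometric Series}, 2nd ed., Cambridge University Press, 2004.
\bibitem{Ho} C.~Hodgson, \emph{Degeneration and regeneration of geometric structures on three-manifolds}, Ph.D. thesis, Princeton, 1986.
\bibitem{HK} C.~Hodgson and S.~Kerckhoff, Universal bounds for hyperbolic Dehn surgery, \emph{Ann. of Math.} 162 (2005).
\bibitem{Ka} R.~Kashaev, The hyperbolic volume of knots from the quantum dilogarithm, \emph{Lett. Math. Phys.} 39 (1997).
\bibitem{KL} L.~Kauffman and S.~Lins, \emph{Temperley--Lieb Recoupling Theory and Invariants of 3-Manifolds}, Princeton University Press, 1994.
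\bibitem{KK} N.~Kurokawa and S.~Koyama, Multiple sine functions, \emph{Forum Math.} 15 (2003).
\bibitem{La} M.~Lackenby, The volume of hyperbolic alternating link complements, with an appendix by I.~Agol and D.~Thurston, \emph{Proc. London Math. Soc.} 88 (2004).
\bibitem{MR} A.~Marden and B.~Rodin, On Thurston's formulation and proof of Andreev's theorem, in \emph{Lecture Notes in Math.} 1435, Springer, 1990.
\bibitem{Ma} G.~Masbaum, Skein-theoretical derivation of some formulas of Habiro, \emph{Algebr. Geom. Topol.} 3 (2003).
\bibitem{MWYY} Y.~Meng, B.~Wu, T.~Yang, and Y.~Yang, On the volume conjectures for Dehn-filled $3$-manifolds along fundamental shadow link complements with big volume, arXiv:2611.08517.
\bibitem{Mo} Y.~Mohanty, The Regge symmetry is a scissors congruence in hyperbolic space, \emph{Algebr. Geom. Topol.} 3 (2003).
\bibitem{MM} H.~Murakami and J.~Murakami, The colored Jones polynomials and the simplicial volume of a knot, \emph{Acta Math.} 186 (2001).
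\bibitem{Mu} J.~Murakami, Complexified tetrahedrons, fundamental groups, and volume conjecture for double twist knots, preprint.
\bibitem{NZ} W.~Neumann and D.~Zagier, Volumes of hyperbolic three-manifolds, \emph{Topology} 24 (1985).
\bibitem{O1} T.~Ohtsuki, On the asymptotic expansion of the Kashaev invariant of the $5_2$ knot, \emph{Quantum Topol.} 7 (2016).
\bibitem{O2} T.~Ohtsuki, On the asymptotic expansions of the Kashaev invariant of hyperbolic knots with seven crossings, \emph{Internat. J. Math.} 28 (2017).
\bibitem{OY} T.~Ohtsuki and Y.~Yokota, On the asymptotic expansions of the Kashaev invariant of the knots with 6 crossings, \emph{Math. Proc. Cambridge Philos. Soc.} 165 (2018).
\bibitem{PR} G.~Ponzano and T.~Regge, Semiclassical limit of Racah coefficients, in \emph{Spectroscopic and Group Theoretical Methods in Physics}, North-Holland, 1968.
\bibitem{Pu} J.~Purcell, An introduction to fully augmented links, \emph{Contemp. Math.} 541 (2011).
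\bibitem{Re} T.~Regge, Symmetry properties of Racah's coefficients, \emph{Nuovo Cimento} 11 (1959).
\bibitem{Ri} I.~Rivin, Euclidean structures on simplicial surfaces and hyperbolic volume, \emph{Ann. of Math.} 139 (1994).
\bibitem{Ro} J.~Roberts, Classical $6j$-symbols and the tetrahedron, \emph{Geom. Topol.} 3 (1999).
\bibitem{Sh} C.~Shen, The Chen--Yang volume conjecture for long integral fillings of fundamental shadow links, arXiv:2609.11839.
\bibitem{Th} W.~Thurston, \emph{The Geometry and Topology of Three-Manifolds}, lecture notes, Princeton, 1980.
\bibitem{vdV} R.~van der Veen, The volume conjecture for augmented knotted trivalent graphs, \emph{Algebr. Geom. Topol.} 9 (2009).
\bibitem{Yo} Y.~Yokota, On the volume conjecture for hyperbolic knots, arXiv:math/0009165.
\end{thebibliography}

\medskip
\noindent\textbf{Correction to a display in the proof of Lemma \ref{lem:kashaev}.} The fraction in the displayed eigenvalue of $T_t$ is inverted. The eigenvalue is $(\{t\}!/\{s\}!)^2\prod_{j=t+1}^s(\lambda_j-\lambda_l)$, as the ratio of theta graphs given there shows. The formula for $c_t$ and everything after it use this correct value.

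\end{document}
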